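# Entire Solutions of Planar Dirichlet Problems: Factorization and the Khavinson–Shapiro Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet problem for the Laplacian with polynomial boundary data. On an ellipsoid every solution is a polynomial, and Khavinson and Shapiro conjectured in 1992 that no other bounded domain has only entire solutions. We prove this conjecture in the plane, in its strongest form: if the solution for every polynomial datum extends harmonically to $\mathbb R^2$, then the domain is an ellipse. The boundary is not assumed to be smooth, connected or algebraic. The proof starts from the factorization $u=g+\rho v$, read in $\mathbb C^2$, and turns it into a dynamical system generated by Schwarz reflection. It uses a uniqueness theorem for series of simple fractions with unbounded poles, which we also prove. As a consequence, boundary-adapted polynomial trial functions can converge faster than geometrically for all polynomial data only on ellipses.

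## 1 Introduction

Given a bounded domain $\Omega\subset\mathbb R^d$ and boundary data $g$, the Dirichlet problem asks for a function $u^\star$ with

$$
\begin{cases}\Delta u^\star=0&\text{in }\Omega,\\ u^\star=g&\text{on }\partial\Omega.\end{cases}\tag{1.1}
$$

Even for polynomial $g$ and analytic $\partial\Omega$, the continuation of $u^\star$ beyond $\Omega$ usually meets singularities. These limit the speed at which polynomial methods converge.

Ellipsoids are an exception. There, polynomial data have polynomial solutions and entire data have entire solutions. Khavinson and Shapiro (1992) conjectured that they are the only exception among bounded domains. The conjecture appears in three forms, according to whether one assumes that polynomial data have polynomial solutions, that entire data have entire solutions, or only that polynomial data have entire solutions. The third form implies the other two.

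### 1.1 Boundary-adapted representations

A standard way to impose the boundary condition exactly is to write $u=g+\rho v$, where $\rho$ vanishes on $\partial\Omega$. Tepakbong, Fan, Zhou and Zhou (2026) base their error analysis for neural PDE solvers on the quotient $v=(u^\star-g)/\rho$. They show that it stays smooth when $\rho$ vanishes to exactly first order, and they call such representations *boundary-adapted*.

A factorization of the same form appears in our problem. If the solutions are entire, then so are the quotients, for a suitable $\rho$. The identity $u^\star=g$ then holds on the whole complex curve $\{\rho=0\}$. What does this force on $\rho$? We first show that $\rho$ must vanish to first order on $\partial\Omega$, and then that $\partial\Omega$ must be an ellipse.

### 1.2 Our contributions

- In Proposition 2.6 we show that entire solvability for polynomial data forces $\partial\Omega$ to be a nonsingular analytic Jordan curve.
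- In Proposition 3.1 we continue the Schwarz reflection in $\partial\Omega$ as a single-valued map whose orbits all end in $\bar\Omega$. Theorem 3.4 shows that this continuation reaches every point outside $\bar\Omega$, up to a polar set.
- In Theorem 3.3 we extend a uniqueness theorem of Beurling for series $\sum b_j/(t-t_j)$ to a class of unbounded sequences $(t_j)$.
- In Theorem 3.5 we prove all three forms of the Khavinson–Shapiro conjecture for $d=2$. Corollary 3.6 gives the consequence for boundary-adapted approximation.

We do not treat $d\ge3$.

### 1.3 Related works

The decomposition of a polynomial as a harmonic polynomial plus a multiple of $\rho$ goes back to Fischer; see Shapiro (1989). Render (2008) and Lundberg and Render (2011) used it to prove the conjecture, in every dimension, for algebraic boundaries satisfying conditions on the homogeneous parts of $\rho$.

In the plane, Ebenfelt (1992), Hansen and Shapiro (1994), Chamberland and Siegel (2001) and Lundberg (2009) treated particular families of algebraic curves. Our chains are the *complex lightning bolts* of Hansen–Shapiro and Lundberg, and Lemma 2.5(i) is their obstruction. Khavinson and Stylianopoulos (2010) characterized ellipses under a bound on the degrees of the solutions. The purely polynomial form has also been studied algebraically, by Render and by Tikaradze, and we claim no priority for that form alone. Khavinson and Lundberg (2018) survey the subject.

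To the best of our knowledge, the two forms involving entire solutions were open in the plane, even for algebraic boundaries. Table 1 summarizes the comparison.

| Paper | Dimension | Setting | Result |
|---|---|---|---|
| Khavinson–Shapiro (1992) | any | ellipsoids | entire data have entire solutions |
| Ebenfelt; Hansen–Shapiro; Chamberland–Siegel; Lundberg | 2 | particular algebraic curves | conjecture confirmed in examples |
| Render (2008); Lundberg–Render (2011) | any | algebraic boundary, conditions on $\rho$ | conjecture for these classes |
| Khavinson–Stylianopoulos (2010) | 2 | polynomial solutions of controlled degree | the domain is an ellipse |
| **This work** | 2 | **every bounded domain** | **all three forms** |

*Table 1. Results on the Khavinson–Shapiro conjecture.*

Several of our tools come from elsewhere. The set $\mathcal T$ below is modelled on the tiling set in the dynamics of Schwarz reflections (Lee, Lyubich, Makarov and Mukherjee, 2023). Choosing preimages at random with harmonic weights is a standard device in complex dynamics and for inner functions. For bounded poles, Theorem 3.3 is due to Beurling, with refinements by Gonchar and Sibilev; see Ross and Shapiro (2002). Our last step is the classical argument identifying the exterior of an ellipse as a null quadrature domain (Sakai, 1981).

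### 1.4 Notations

We identify $\mathbb R^2$ with $\mathbb C$ and embed it in $\mathbb C^2$ by $z\mapsto(z,\bar z)$. Data are polynomials, or entire functions, of $(z,w)\in\mathbb C^2$. We write $D_R=\{|z|<R\}$, and $\|g\|_R$ for the maximum of $|g|$ on $\bar D_R\times\bar D_R$. For an antiholomorphic map $\sigma$, $|\sigma'|$ is the modulus of the derivative of $\bar\sigma$. Area measure is $dA$. The Green function of a domain $V$ is $\mathsf G_V$, normalized by $-\Delta\mathsf G_V=\delta$. Discs count as ellipses.

### 1.5 Statement on AI usage

This paper, including its proofs, was produced by an AI system. It has not been refereed or machine-checked. The account of earlier work on the conjecture is given from memory.

## 2 Problem setup

Let $\Omega\subset\mathbb C$ be bounded, open and connected, with $0\in\Omega$. Put
$$K=\bar\Omega,\qquad \Gamma=\{(z,\bar z):z\in\partial\Omega\}.$$
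Let $\Omega_\infty$ be the unbounded component of $\mathbb C\setminus K$. Our only assumption is the following.

**A.1** For every polynomial $g$ there is a harmonic function on $\mathbb R^2$ that equals $g$ at every point of $\partial\Omega$.

Ellipses satisfy it, by the following classical result.

**Theorem 2.1** (Fischer; Khavinson and Shapiro, 1992). *On an ellipse, the solution of (1.1) is a polynomial when $g$ is a polynomial, and is entire when $g$ is entire.*

Assumption A.1 is in force from here to the end of Section 3.2, and in Appendices A and B. The solution for $g$ is unique, and has the form $\phi_g(z)+\psi_g(\bar z)$ with $\phi_g,\psi_g$ entire and $\psi_g(0)=0$. The maximum principle and interior gradient estimates give, for each compact $E\subset\Omega$,

$$|\phi_g(z)|+|\psi_g(\bar z)|\le C_E\max_\Gamma|g|,\qquad z\in E.\tag{2.1}$$

### 2.1 The complex boundary curve

**Lemma 2.2.** *Every $q\in\partial\Omega$ lies in the closure of $\Omega_\infty$. In particular, $\partial\Omega$ has no isolated points.*

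*Proof.* Let $u$ be the solution for the datum $|z-q|^2$. It is nonnegative on $\partial\Omega_\infty\subset\partial\Omega$, hence on the compact set $\mathbb C\setminus\Omega_\infty$. If $q$ were interior to that set, then $u(q)=0$ would be a local minimum and $u$ would vanish identically, which is false. Every small circle about $q$ therefore meets both $\Omega$ and $\Omega_\infty$, and so meets $\partial\Omega$. ∎

**Proposition 2.3.** *There is a closed analytic curve $X\subset\mathbb C^2$ that contains $\Gamma$ and is invariant under $(z,w)\mapsto(\bar w,\bar z)$, with a reduced entire equation $\rho=0$, such that for every polynomial $g$*
$$\phi_g(z)+\psi_g(w)=g(z,w)+\rho(z,w)\,v_g(z,w),\qquad v_g\text{ entire}.\tag{2.2}$$

*Proof.* Let $Z$ be the common zero set of all entire functions vanishing on $\Gamma$. It is analytic and has the stated symmetry. The functions $\phi_g+\psi_g-g$ vanish on $\Gamma$, and for $g=zw$ this function is not identically zero. Hence $\dim Z\le1$.

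Let $X$ be $Z$ without its isolated points. Lemma 2.2 gives $\Gamma\subset X$. Since the second Cousin problem is solvable on $\mathbb C^2$, the curve $X$ has a global reduced equation $\rho$. This $\rho$ divides every entire function vanishing on $X$. ∎

### 2.2 Chains

**Definition 2.4.** Write $z\sim z'$ if $(z,\bar z')\in X$. This is a closed symmetric relation. A *walk* is a sequence $z_0\sim z_1\sim\dots\sim z_n$ with $n\ge1$. It is a *chain* if $z_{j-1}\ne z_{j+1}$ for $0<j<n$. Its *edges* are the points of $X$ given by
$$e_j=(z_j,\bar z_{j+1})\quad(j\text{ even}),\qquad e_j=(z_{j+1},\bar z_j)\quad(j\text{ odd}).$$
Infinite chains are defined in the same way.

By (2.2), alternating sums along a walk telescope:

$$
\sum_{j=0}^{n-1}(-1)^jg(e_j)=\begin{cases}\phi_g(z_0)-\phi_g(z_n),&n\text{ even},\\ \phi_g(z_0)+\psi_g(\bar z_n),&n\text{ odd}.\end{cases}\tag{2.3}
$$

A *Lagrange factor* for a point $e$ of a finite set is a polynomial equal to $1$ at $e$ and to $0$ at the other points of the set.

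**Lemma 2.5.**

1. *The edges of a chain are pairwise distinct.*
2. *No chain has both endpoints in $\Omega$.*
3. *$X$ contains no line $z=\mathrm{const}$ or $w=\mathrm{const}$. Consequently, given a walk $z_0,\dots,z_n$, every point close enough to $z_0$ starts a walk whose vertices are as close as we wish to $z_0,\dots,z_n$.*

We refer to these parts as (i)–(iii).

*Proof.* (i) Form the bipartite graph with one vertex for each value of $z$ and one for each value of $w$, in which each point of $X$ joins its two coordinates. A chain is a walk without backtracking in this graph. If it repeated a vertex, it would contain a simple cycle. By (2.2), the alternating sum of every polynomial over the edges of that cycle vanishes. A Lagrange factor contradicts this.

(ii) Suppose $z_0,z_n\in\Omega$. Then $e_0\notin\Gamma$. Use the coordinates $z=x_1+ix_2$, $w=x_1-ix_2$, and write $e_0=a+ib$ with $a,b\in\mathbb R^2$. The polynomial $Q=(x_1-a_1)^2+(x_2-a_2)^2$ is real on $\Gamma$, and there it is strictly larger than $Q(e_0)=-|b|^2$. With $M=\max_\Gamma Q$, put
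$$P=\frac{M-Q}{M-Q(e_0)}.$$
Then $P(e_0)=1$ and $0\le P<1$ on $\Gamma$.

Let $L$ be a Lagrange factor for $e_0$ among the edges, and take $g=LP^m$. The left side of (2.3) equals $1$ for every $m$. The right side tends to $0$ by (2.1), a contradiction.

(iii) If $X$ contained such a line, then by symmetry some point $y$ would be related to every point of $\mathbb C$. For distinct $a,b\in\Omega$, the chain $a\sim y\sim b$ would contradict (ii). Both coordinates are therefore nonconstant on every local branch of $X$, so they are open maps on $X$. Apply this one step at a time along the walk. ∎

A small perturbation of a chain is again a chain, since the inequalities $z_{j-1}\ne z_{j+1}$ persist.

### 2.3 Ensuring regularity of the boundary

The next result shows that first-order vanishing of $\rho$ is automatic. Its proof is in Appendix A.

**Proposition 2.6.** *The gradient of $\rho$ does not vanish on $\Gamma$, and $\Omega$ is the interior of an analytic Jordan curve. Near $\partial\Omega$ there is an antiholomorphic involution $\sigma_0$ that fixes $\partial\Omega$ pointwise, exchanges its two sides, and satisfies $z\sim\sigma_0(z)$.*

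Fix a smooth closed Jordan domain $K'$ containing $K$ in its interior, so close to $K$ that $\sigma_0(K'\setminus K)\subset\Omega$. Fix $R_0$ with $K'\subset D_{R_0}$.

## 3 Main results

### 3.1 Continuation of the reflection

Let $\mathcal T$ consist of $K$ and all points joined to $K$ by a walk.

**Proposition 3.1.** *The set $\mathcal T$ is open. Every $z\in\mathcal T\setminus K$ starts exactly one chain $z_0,\dots,z_n$ with $z_n\in K$ and $z_0,\dots,z_{n-1}\notin K$. Call it the entrance chain of $z$, and put*
$$\sigma(z)=z_1,\qquad \ell(z)=n.$$
*Then $\sigma$ is antiholomorphic and locally nonconstant on $\mathcal T\setminus K$, and it equals $\sigma_0$ on $K'\setminus K$. On compact subsets of $\mathcal T\setminus K$, the lengths and the vertices of the entrance chains are bounded.*

*Proof.* Openness follows from $K'\subset\mathcal T$ and Lemma 2.5(iii). A shortest walk from $z$ to $K$ is an entrance chain, which gives existence.

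Suppose $z$ has two entrance chains. Joining their tails at the vertex where they first separate gives a chain $y_0,\dots,y_m$ with $m\ge2$, endpoints in $K$, and all other vertices outside $K$. Perturb it so that $y_0\in\Omega$. There are two cases.

- If the new $y_m$ lies outside $K$, append $\sigma_0(y_m)\in\Omega$. This point differs from $y_{m-1}\notin K$.
- If the new $y_m$ lies in $K$, perturb again from that end, so that $y_m\in\Omega$ while $y_0$ stays in $\Omega$.

Both cases contradict Lemma 2.5(ii). The entrance chain is therefore unique.

For $\zeta$ near $z$, perturb the entrance chain of $z$ to a chain $\zeta,\zeta_1,\dots,\zeta_n$. If $\zeta_n\notin K$, append $\sigma_0(\zeta_n)$. The result is the entrance chain of $\zeta$. This proves the continuity of $\sigma$ and the local bounds.

The graph of the continuous function $\bar\sigma$ lies in $X$. So $\bar\sigma$ is holomorphic away from a discrete set, and hence everywhere. It is locally nonconstant by Lemma 2.5(iii). Finally, on $K'\setminus K$ the entrance chain is $z,\sigma_0(z)$. ∎

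Set $\ell=0$ on $K$. Let $U$ be the component of $\mathcal T$ containing $K$, and put $W=U\setminus K$. The set $W$ is connected, because $K$ is a smooth closed Jordan domain in $U$. Its image under $\sigma$ is a connected subset of $\mathcal T$ that meets $\Omega$. Therefore
$$\sigma(W)\subset U,\qquad \ell\circ\sigma=\ell-1\ \text{ on }W,\qquad \partial U\cap\mathcal T=\emptyset.$$

**Lemma 3.2.** *At least one of the following holds.*

**(I)** *For every $R$ there is $R'$ such that the entrance chain of each point of $W\cap D_R$ lies in $\bar D_{R'}$.*

**(II)** *The set $\mathbb C\setminus U$ meets the circle $|z|=R$ for every sufficiently large $R$.*

*Proof.* For $z\in\partial K'$, apply (2.2) at $(z,\overline{\sigma_0z})$ and at $(\sigma_0z,\bar z)$. With (2.1) and the maximum principle, this gives
$$|\phi_g(z)|+|\psi_g(\bar z)|\le C\|g\|_{R_0},\qquad z\in K.\tag{3.1}$$

Suppose (II) fails. Then there are arbitrarily large $R>R_0$ for which the circle $|z|=R$ lies in $W$. The entrance chains starting on such a circle have bounded length and lie in some $\bar D_{R'}$. By (2.3) and (3.1), $|\phi_g|\le C\|g\|_{R'}$ on the circle, hence on $\bar D_R$. So the edges of the entrance chain of any point of $W\cap D_R$ satisfy
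$$\Big|\sum_j(-1)^jg(e_j)\Big|\le C\|g\|_{R'}$$
for every polynomial $g$.

If a vertex had modulus larger than $R'$, some edge $e$ would have a coordinate $\xi\in\{z,w\}$ with $|\xi(e)|>R'$. Take $g=L\cdot(\xi/\xi(e))^m$, with $L$ a Lagrange factor for $e$. Letting $m\to\infty$ gives a contradiction. Thus (I) holds. ∎

### 3.2 The continuation misses only a polar set

Call a sequence $(t_j)_{j\ge0}$ of complex numbers *tempered* if
$$\inf_{R\ge1}\ \liminf_{n\to\infty}\ \frac1n\,\#\{j\ge0:\ |t_j|>R(1+j/n)^4\}=0.$$
Bounded sequences are tempered. A tempered sequence is $O(j^4)$ and has a bounded subsequence. The following result is proved in Appendix C.

**Theorem 3.3.** *Let $(t_j)$ be a tempered sequence of distinct complex numbers, and let $|b_j|\le Cq^j$ for some $q<1$. If $\sum_jb_jP(t_j)=0$ for every polynomial $P$, then every $b_j$ is zero.*

In Appendix B we use it to prove the central step.

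**Theorem 3.4.** *The set $\mathbb C\setminus U$ is polar.*

In outline, if the complement were not polar, backward orbits of $\sigma$ would branch, and typical ones would contract exponentially. Differentiating (2.3) along two such orbits gives two series for the same number $\phi_g'(z_0)$. Their difference contradicts Theorem 3.3.

### 3.3 Main result: the Khavinson–Shapiro conjecture in the plane

**Theorem 3.5.** *For a bounded domain $\Omega\subset\mathbb R^2$, the following are equivalent.*

(a) *$\Omega$ is the interior of an ellipse.*

(b) *Every polynomial agrees on $\partial\Omega$ with a harmonic polynomial.*

(c) *Every entire function agrees on $\partial\Omega$ with a harmonic function on $\mathbb R^2$.*

(d) *Every polynomial agrees on $\partial\Omega$ with a harmonic function on $\mathbb R^2$.*

*Proof.* By Theorem 2.1, (a) implies (b) and (c). Each of these implies (d). Assume (d), which is A.1.

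*Extension of $\sigma$.* By Theorem 3.4, the closed set $\mathbb C\setminus U$ is polar. It therefore has zero length and misses almost every circle about $0$. So (II) fails and (I) holds. In particular, $\sigma$ is bounded on bounded subsets of $W$. Closed polar sets are removable for bounded holomorphic functions, so $\sigma$ extends antiholomorphically to $\mathbb C\setminus K$.

*Invariant compact sets.* For $r>R_0$, let $V$ be the closure of the union of $K$ and the entrance chains of all points of $W\cap D_r$. It is compact by (I), it contains $\bar D_r$, and $\sigma(V\setminus K)\subset V$.

Let $\hat V$ be the union of $V$ and the bounded components of its complement. This is the polynomial hull of $V$. Apply the maximum principle to $P\circ\sigma$ on each such component, for every polynomial $P$ in one variable. This gives
$$\sigma(\hat V\setminus K)\subset\hat V.$$

*Growth of $\sigma$.* Put $\delta=\operatorname{dist}(0,\mathbb C\setminus\hat V)\ge r$. The complement of $\hat V$ is connected, so it contains a simple arc from a point of modulus less than $2\delta$ to infinity. The complement $G$ of this arc is simply connected and contains $\hat V\supset\bar D_\delta$.

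Let $\Phi:G\to D_1$ be conformal with $\Phi(0)=0$. The Schwarz lemma and Koebe's theorems give
$$|\Phi(\zeta)|\le\frac{|\zeta|}{\delta}\quad(|\zeta|<\delta),\qquad |\Phi^{-1}(\xi)|\le\frac{8\delta|\xi|}{(1-|\xi|)^2}\quad(|\xi|<1).$$
Let $C_0=\max_{|z|=R_0}|\sigma|$ and take $r>\max(C_0,2R_0)$. On the annulus $R_0\le|z|\le\delta$ we have $|\Phi\circ\sigma|<1$. On its inner circle we have $|\Phi\circ\sigma|\le C_0/\delta$. By the three circles theorem, on $|z|=\delta/2$,
$$|\Phi\circ\sigma|\le(C_0/\delta)^{\log2/\log(\delta/R_0)}.$$
The right side tends to $1/2$ as $r\to\infty$. For large $r$ it is at most $2/3$, and then $|\sigma|\le48\delta$ on $|z|=\delta/2$. Since $\delta$ can be arbitrarily large, Cauchy's estimates show that $S=\bar\sigma$ has at most a simple pole at infinity.

*Identification of the boundary.* Let $\Psi(\zeta)=\sum_{n\le1}a_n\zeta^n$ map $\{|\zeta|>1\}$ conformally onto $\mathbb C\setminus K$. The function $S\circ\Psi$ has at most a simple pole at infinity. Its boundary values on $|\zeta|=1$ are $\overline{\Psi(\zeta)}=\sum_{n\le1}\bar a_n\zeta^{-n}$. Comparing Fourier coefficients gives $a_n=0$ for $n\le-2$. Hence the Jordan curve $\partial\Omega$ is parametrized by
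$$a_1e^{i\vartheta}+a_0+a_{-1}e^{-i\vartheta},$$
and it is an ellipse. ∎

The theorem limits how fast the residual of a boundary-adapted polynomial method can decay.

**Corollary 3.6.** *Let $\Omega$ be a bounded planar domain other than an ellipse. Let $\rho$ be any entire function that vanishes on $\partial\Omega$ and is positive in $\Omega$. Put*
$$\mathcal R_N(g)=\inf_{\deg v\le N}\|\Delta(g+\rho v)\|_{L^2(\Omega)}^2.$$
*Then $\limsup_N\mathcal R_N(g)^{1/N}>0$ for some polynomial $g$.*

*Proof.* Suppose $\mathcal R_N(g)^{1/N}\to0$, and let $v_N$ be minimizers. Since $\rho(v_{N+1}-v_N)\in H^1_0(\Omega)$, Poincaré's inequality bounds its $L^2$ norm by a constant times that of its Laplacian. On a closed square $Q\subset\Omega$ we may divide by $\rho$, which gives
$$\|v_{N+1}-v_N\|_{L^2(Q)}^{1/N}\to0.$$
Expansion in Legendre polynomials gives $\|p\|_R\le C_R^{N+1}\|p\|_{L^2(Q)}$ for polynomials $p$ of degree at most $N$. So $v_N$ converges locally uniformly on $\mathbb C^2$ to an entire function $v$.

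The function $g+\rho v$ is harmonic on $\Omega$, hence on $\mathbb R^2$, and it equals $g$ on $\partial\Omega$. If this happened for every polynomial $g$, Theorem 3.5 would make $\Omega$ an ellipse. ∎

## 4 Illustrative examples

**The ellipse.** Fix $0<c<1$ and put $J(\zeta)=\zeta+c/\zeta$. For the ellipse $J(\{|\zeta|=1\})$, the curve $X$ is parametrized by $(J(\zeta),J(1/\zeta))$. For $|\zeta|>1$ one finds $\sigma(J(\zeta))=J(c\bar\zeta)$. Each step multiplies $|\zeta|$ by $c$ until the orbit enters $K$, so $U=\mathbb C$.

**A cubic oval.** For small $\varepsilon>0$, the curve $1-x^2-y^2+\varepsilon(x^3-3xy^2)=0$ has an oval near the unit circle. The datum $x^2+y^2$ has the polynomial solution $1+\varepsilon(x^3-3xy^2)$, so this datum alone cannot detect ellipses. The leading form is a product of distinct real linear factors, so criteria requiring a nonnegative factor do not apply. By Theorem 3.5, some other polynomial has a solution that is not entire.

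**A transcendental boundary.** The same conclusion holds for $\{x^2+y^2<1+\varepsilon\sin x\}$ with small $\varepsilon>0$, where methods for algebraic boundaries are unavailable.

## 5 Conclusion and future work

We have shown that ellipses are the only bounded planar domains on which all polynomial Dirichlet data have entire solutions. The factorization $u=g+\rho v$ carries the boundary condition to a complex curve. The maximum principle on $\Omega$ then forces the Schwarz reflection to continue as a single-valued map, and this map can grow at most linearly.

Our argument relies on the splitting of harmonic functions as $\phi(z)+\psi(\bar z)$, which has no direct analogue for $d\ge3$. It also does not identify a datum whose solution is singular. It would be interesting to know whether data of bounded degree already characterize ellipses.

## Appendix A. Proof of Proposition 2.6

Fix $q\in\partial\Omega$ and use coordinates centred at $(q,\bar q)$. Let $\mathcal O$ be the local ring of holomorphic germs, $\mathfrak m$ its maximal ideal, and $\mu$ the order of vanishing of $\rho$.

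**The multiplicity is at most two.** By (2.2), the space $\mathcal O/((\rho)+\mathfrak m^k)$ is spanned by $1$ and the powers $z^j,w^j$ with $0<j<k$. For $k\ge\mu$ its dimension is $\mu k-\binom\mu2$. This is at most $2k-1$ for all large $k$, so $\mu\le2$.

Since $q$ is not isolated in $\partial\Omega$, the tangent cone of $X$ contains the complexification of a real line. After a rotation, this line is $w=z$. If $\mu=2$, the symmetry of $X$ preserves the second line of the cone as well. That line is then $w=\lambda z$ with $|\lambda|=1$. We exclude $\lambda\ne1$ and $\lambda=1$ in turn.

**Transversal branches.** If $\lambda\neq1$, then $X$ has two smooth branches $w=S_1(z)$ and $w=S_2(z)$, each invariant under the symmetry. The maps $\sigma_i=\bar S_i$ are the reflections in two transversal analytic arcs, whose union contains $\partial\Omega$ near $0$. So $\Omega$ contains one of the four curvilinear sectors between the arcs.

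The holomorphic germ $\tau=\sigma_2\circ\sigma_1$ has $|\tau'(0)|=1$. Choose $n\ge1$ such that $\tau'(0)^n$ is very close to $1$. For a small $z_0$ on the bisector of the sector, $\tau^n(z_0)$ lies in the sector too. The sequence
$$z_0,\ \sigma_1z_0,\ \sigma_2\sigma_1z_0,\ \dots,\ \tau^nz_0$$
is a chain, because $\sigma_1(z)\ne\sigma_2(z)$ for small $z\neq0$. This contradicts Lemma 2.5(ii).

**A double tangent.** If $\lambda=1$, Weierstrass preparation writes $X$ as $(w-A(z))^2=B(z)$, with $A(z)=z+O(z^2)$ and $0\not\equiv B(z)=O(z^3)$. Put
$$W_\pm(t)=A(t^2)\pm\sqrt{B(t^2)}.$$
These are distinct holomorphic germs with $(t^2,W_\pm(t))\in X$. Write $W_\pm=\eta_\pm^2$ with $\eta_\pm(t)=t+O(t^2)$. The germ $\tau=\eta_-^{-1}\circ\eta_+$ satisfies
$$W_-\circ\tau=W_+,\qquad \tau(t)=t+at^{\nu+1}+\cdots,\quad a\ne0,\ \nu\ge1.$$

In the Leau–Fatou coordinate $\zeta=-1/(\nu at^\nu)$, the map $\tau$ becomes $\zeta\mapsto\zeta+1+O(|\zeta|^{-1/\nu})$. Start at $\zeta=iM$ with $M$ large. By induction, the forward and backward iterates satisfy $|\zeta_n-iM-n|\le|n|/10$. We obtain an orbit $(t_n)_{n\in\mathbb Z}$ of $\tau$ with
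$$0<|t_n|\le C(M+|n|)^{-1/\nu}.$$

Set $z_{2n}=t_n^2$ and $z_{2n+1}=\overline{W_+(t_n)}$. This is a two-sided chain, since $\tau(t)\ne\pm t$ and $W_+(t)\ne W_-(t)$ for small $t\ne0$. Its edges are distinct and tend to $(0,0)$. By (2.3), for every polynomial $g$,
$$\sum_{j=-2N}^{2N-1}(-1)^jg(e_j)=\phi_g(z_{-2N})-\phi_g(z_{2N})\longrightarrow0.$$

Only finitely many edges have a first coordinate of modulus at least $|z_0|$. Let $L$ be a Lagrange factor for $e_0$ among them, and take $g=L\cdot(z/z_0)^m$ with $m\ge\nu$. The series then converges absolutely, and its sum is $0$. As $m\to\infty$, dominated convergence shows that the sum tends to $1$. This is a contradiction.

**Conclusion.** Thus $\mu=1$, and $X$ is locally a graph $w=S(z)$. By symmetry, $\bar S$ is an antiholomorphic involution. Its fixed points form an analytic arc that contains $\partial\Omega$ near $q$.

Each side of the arc is connected and misses $\partial\Omega$. By Lemma 2.2, one side lies in $\Omega$ and the other in $\Omega_\infty$. So $\partial\Omega$ coincides locally with the arc, and it is a finite union of disjoint analytic Jordan curves.

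Each of these curves separates the connected sets $\Omega$ and $\Omega_\infty$. It therefore contains $\bar\Omega\cap\bar\Omega_\infty=\partial\Omega$, so there is only one curve. The local reflections agree on overlaps and define $\sigma_0$. ∎

## Appendix B. Proof of Theorem 3.4

Suppose that $\mathbb C\setminus U$ is not polar, so that $U$ has a Green function.

### B.1 Preliminaries

We use four standard facts; see Ransford (1995) and Garnett and Marshall (2005).

- **Riesz decomposition.** On a domain with a Green function, a nonnegative superharmonic function $s$ is the sum of the Green potential of $-\Delta s$ and a nonnegative harmonic function.
- **Extended maximum principle.** On a domain with nonpolar complement, a bounded harmonic function that tends to $0$ at every finite boundary point vanishes.
- **Frostman's theorem.** For a compact nonpolar set $E$, there is a nonnegative harmonic function on $\mathbb C\setminus E$ that tends to $+\infty$ at infinity.
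- **Beurling's estimate.** If $p\le1$ is continuous and subharmonic on $D_1$, and $\min_{|z|=r}p\le0$ for every $r\in(a,1)$, then $p(z)\le C\max(a,|z|)^{1/2}$. The constant is absolute.

Let $\varepsilon(R)$ be the supremum of $p(0)$ over continuous subharmonic functions $p$ on $D_R$ with $0\le p\le1$ and $p=0$ off $U$. Comparison with Frostman's function for a compact nonpolar $E\subset\mathbb C\setminus U$, and Beurling's estimate, give respectively
$$\varepsilon(R)\to0\ \text{ as }R\to\infty,\qquad \varepsilon(R)\le CR^{-1/2}\ \text{ in case (II)}.\tag{B.1}$$

Exhaust $U$ by smooth domains $U_m\Subset U$ containing $K'$. Let $H_m$ be the continuous function that equals $1$ on $K$, vanishes off $U_m$, and is harmonic on $U_m\setminus K$. Put $H=\lim_mH_m$.

On $W$, the function $H$ is the harmonic measure of $\partial\Omega$. It is continuous and superharmonic on $U$. Comparing with $H_m$ gives
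$$H\le C\,\mathsf G_U(0,\cdot)\quad\text{on }W.\tag{B.2}$$
In particular $H$ is not constant, so $0<H<1$ on $W$. Put $\theta=\max_{\partial K'}H<1$.

**Lemma B.1.** *We have $H\le H\circ\sigma$ on $W$, $H\le\theta\,H\circ\sigma$ on $U\setminus K'$, and $H\le\theta^{\ell-1}$ on $W$. Moreover, $H(\sigma z)\to0$ as $z\in W$ tends to any finite point of $\partial U$.*

*Proof.* The function $H\circ\sigma$ is positive and superharmonic on $W$, and it equals $1$ on $K'\setminus K$. The maximum principle gives $H_m\le\theta\,H\circ\sigma$ on $U_m\setminus K'$. This proves the first two inequalities. The third follows by iteration, since points with $\ell\ge2$ lie outside $K'$.

In case (II), apply Beurling's estimate to $H_m(R_1/z)$, with $R_1$ large. It shows that $H(z)\to0$ as $z\to\infty$.

Now suppose $z_k\to\zeta\in\partial U$ and $H(\sigma z_k)\ge\eta>0$. The entrance chains of the $z_k$ then have bounded length, and $H\ge\eta$ at all their vertices after the first. These vertices stay bounded: by Lemma 3.2 in case (I), and by the decay of $H$ at infinity in case (II). A subsequence of the chains converges to a walk from $\zeta$ to $K$. This contradicts $\zeta\notin\mathcal T$. ∎

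### B.2 Conservation of harmonic measure

**Lemma B.2.** *For almost every $z\in W$,*
$$\sum_{y\in W:\ \sigma(y)=z}H(y)=H(z).$$

*Proof.* Let $0\le\xi\in C_c^\infty(W)$, and put $\xi^*=(\xi\circ\sigma)|\sigma'|^2$ on $W$. Both functions vanish near $\partial\Omega$.

Let $k=\mathsf G_U\xi$. Comparison on the domains $U_m$ gives $0\le k\le CH$. So $k$ and $k\circ\sigma$ are bounded superharmonic functions on $W$, with $-\Delta k=\xi$ and $-\Delta(k\circ\sigma)=\xi^*$. They agree on $\partial\Omega$. By Lemma B.1, both tend to $0$ at the finite points of $\partial U$.

The harmonic parts of their Riesz decompositions on $W$ are therefore bounded and have the same boundary values. These parts coincide, and we get
$$k\circ\sigma-k=\mathsf G_W\xi^*-\mathsf G_W\xi.$$

Take the flux of both sides through $\partial\Omega$, with the normal $\nu$ pointing into $W$. Since $k$ is harmonic near $K$, its flux is zero. Since $\partial_\nu(k\circ\sigma)=-\partial_\nu k$ on $\partial\Omega$, the flux of $k\circ\sigma$ is zero too. The flux of $\mathsf G_W(\cdot,y)$ is the harmonic measure $H(y)$. Hence
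$$\int H\xi^*\,dA=\int H\xi\,dA.$$
By the change of variables $z=\sigma(y)$, the left side equals $\int\xi(z)\sum_{\sigma(y)=z}H(y)\,dA(z)$. As $\xi$ is arbitrary, the lemma follows. ∎

### B.3 Random backward orbits

Choose a smooth, concave, nondecreasing function $\Theta$ on $[0,1]$ that equals the identity on a neighbourhood of $[0,\theta]$ and is constant near $1$. Define $h_0=\Theta(H)$, and recursively
$$h_{n+1}=h_n\circ\sigma\ \text{ on }W,\qquad h_{n+1}=\Theta(1)\ \text{ on }K.$$
Each $h_n$ is constant near $K$, is smooth on $U$, and takes values in $[0,1]$.

Put $\chi_n=-\Delta h_n$. Then $\chi_0=-\Theta''(H)|\nabla H|^2$ is nonnegative, not identically zero, and compactly supported in $K'\setminus K$. Also
$$\chi_n=(\chi_0\circ\sigma^n)\,|(\sigma^n)'|^2\ \text{ on }\{\ell=n+1\},\qquad \chi_n=0\ \text{ elsewhere}.$$

Choose $z_0$ at random with density $H\chi_0/Z$, where $Z=\int H\chi_0\,dA$. Given $z_n$, choose a preimage $z_{n+1}\in W$ of $z_n$ under $\sigma$, with probability $H(z_{n+1})/H(z_n)$.

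The forward images of the exceptional set of Lemma B.2, and of the critical points of $\sigma$, form a null set. So the process is almost surely well defined and meets no critical point. Change of variables shows that $z_n$ has density $H\chi_n/Z$. The sequence $(z_n)$ is a chain, because $\ell$ increases along it.

Let $(\tilde z_n)$ be a second copy, with $\tilde z_0=z_0$ and conditionally independent of the first. Put
$$d_n=|(\sigma^n)'(z_n)|^{-1},\qquad \tilde d_n=|(\sigma^n)'(\tilde z_n)|^{-1},\qquad m_n=\max(|z_n|,|\tilde z_n|).$$

**Lemma B.3.** *With positive probability, the two chains are different, $(m_n)$ is tempered, and $d_n+\tilde d_n\le Cq^n$ for some $C$ and some $q<1$.*

*Proof.* Given $z_0$, any particular path of $n$ steps has probability $H(z_n)/H(z_0)\le\theta^n$. So the two chains differ almost surely.

*Tails.* Let $p_m=\mathsf G_{U_m}(\chi_n\mathbf 1_{\{|y|>R\}})$, extended by zero. The maximum principle gives $0\le p_m\le h_n\le1$ on $U_m$. The function $p_m$ is continuous and subharmonic on $D_R$, and it vanishes off $U$. Thus $p_m(0)\le\varepsilon(R)$. Letting $m\to\infty$ and using (B.2), we get, uniformly in $n$,
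$$\mathbb P(|z_n|>R)\le C\varepsilon(R).\tag{B.3}$$

*Temperedness in case (I).* By (B.1) and (B.3), there is $R$ with $\mathbb P(m_n<R)\ge1/2$ for all $n$. With probability at least $1/2$, the event $m_n<R$ occurs infinitely often. When it occurs, the earlier vertices belong to the entrance chains of $z_n$ and $\tilde z_n$, so they lie in $\bar D_{R'}$. On this event $(m_n)$ is bounded.

*Temperedness in case (II).* For large $R$, (B.1) and (B.3) give
$$\mathbb E\,\#\{j:m_j>R(1+j/n)^4\}\le CR^{-1/2}\sum_{j\ge0}(1+j/n)^{-2}\le C'nR^{-1/2}.$$
Apply Fatou's lemma and let $R\to\infty$. It follows that $(m_n)$ is almost surely tempered.

*Contraction.* Since $H\le\theta^n$ on $\{\ell=n+1\}$,
$$\mathbb E\,\frac{d_n^2}{(1+|z_n|^2)^2}=\frac1Z\int_{\{\ell=n+1\}}\frac{H(y)\,\chi_0(\sigma^ny)}{(1+|y|^2)^2}\,dA(y)\le C\theta^n.$$
By Markov's inequality and the Borel–Cantelli lemma, almost surely $d_n\le\theta^{n/4}(1+|z_n|^2)$ for all large $n$. The same holds for $\tilde d_n$. A tempered sequence grows at most polynomially, so the claim follows. ∎

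### B.4 The contradiction

Fix two chains as in Lemma B.3. For each $j$, let $\iota_j$ be the local inverse of $\sigma^j$ that sends $z_0$ to $z_j$. It is holomorphic for even $j$ and antiholomorphic for odd $j$.

The edges $e_j(\zeta)$ of the chain $\zeta,\iota_1(\zeta),\iota_2(\zeta),\dots$ are therefore holomorphic in $\zeta$ near $z_0$. Write $e_j$ and $e_j'$ for their values and derivatives at $z_0$. The two components of $e_j'$ have moduli $d_j$ and $d_{j+1}$, in some order. In particular $e_j'\neq0$.

Differentiate (2.3) at $\zeta=z_0$. The term coming from the endpoint $z_n$ has modulus $|\phi_g'(z_n)|\,d_n$ or $|\psi_g'(\bar z_n)|\,d_n$. Since $\phi_g$ and $\psi_g$ are entire, it tends to $0$ along a subsequence on which $z_n$ is bounded. Hence, for every polynomial $g$,
$$\phi_g'(z_0)=\sum_{j\ge0}(-1)^j\,dg(e_j)[e_j'].$$
The series converges absolutely, because $e_j=O(j^4)$ and $e_j'=O(q^j)$. The same formula holds for the edges $\tilde e_j$ of the second chain.

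Let $i$ be the last index up to which the chains agree. Subtract the two formulas; the terms with $j<i$ cancel. The remaining edges belong to the two-sided chain $\dots,\tilde z_{i+1},z_i,z_{i+1},\dots$, so they are pairwise distinct by Lemma 2.5(i).

Choose a linear form $\lambda=z+cw$ that is injective on these edges and has $\lambda(e_i')\ne0$. Only countably many values of $c$ are excluded. For $j\ge0$, define
$$t_{2j}=\lambda(e_{i+j}),\quad b_{2j}=(-1)^j\lambda(e'_{i+j}),\qquad t_{2j+1}=\lambda(\tilde e_{i+j}),\quad b_{2j+1}=-(-1)^j\lambda(\tilde e'_{i+j}).$$
Taking $g=P\circ\lambda$ gives $\sum_lb_lP'(t_l)=0$ for every polynomial $P$, and every polynomial is of the form $P'$.

The $b_l$ decay geometrically, and $b_0\ne0$. The sequence $(t_l)$ is tempered, because $(m_n)$ is and
$$|t_{2j}|,\ |t_{2j+1}|\le C\max(m_{i+j},m_{i+j+1}).$$
This contradicts Theorem 3.3. ∎

## Appendix C. Proof of Theorem 3.3

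The series
$$r(t)=\sum_j\frac{b_j}{t-t_j}$$
converges in $L^1_{\rm loc}(\mathbb C)$, and $\bar\partial r=\pi\sum_jb_j\delta_{t_j}$. It is enough to show that $r=0$ almost everywhere.

For a polynomial $P$, the quotient $(P(t)-P(s))/(t-s)$ is a polynomial in $s$. The hypothesis therefore gives, almost everywhere,
$$P(t)\,r(t)=\sum_j\frac{b_jP(t_j)}{t-t_j}.\tag{C.1}$$

**Step 1: $r$ vanishes on a set of positive area.** We multiply by a polynomial that vanishes exactly at the large poles, and then divide by it again.

Choose $\kappa>0$ with $qe^{12\kappa}<1$. By temperedness, there is $R$ such that, for infinitely many $n$, the set
$$J_n=\{j:|t_j|>R(1+j/n)^4\}$$
has at most $\kappa n$ elements. For such $n\ge1/\kappa$, put
$$E_n(s)=\prod_{j\in J_n}\Big(1-\frac s{t_j}\Big),\qquad P_n(s)=(s/R)^{\lceil\kappa n\rceil}E_n(s).$$
Then $P_n(t_j)=0$ for $j\in J_n$. For $j\notin J_n$,
$$|P_n(t_j)|\le2^{\kappa n}(1+j/n)^{12\kappa n}\le2^{\kappa n}e^{12\kappa j}.$$
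Hence $\sum_j|b_jP_n(t_j)|\le C2^{\kappa n}$.

Let $\mathcal A=\{MR<|t|<2MR\}$, where $M\ge1$ will be fixed below. By (C.1) and Markov's inequality, $|P_nr|\le C'2^{\kappa n}$ on at least three quarters of $\mathcal A$. Here $C'$ does not depend on $n$.

The mean of $\log^-|1-t/a|$ over $\mathcal A$ is at most an absolute constant $C_0$, for every $a\ne0$. So $|E_n|\ge e^{-2C_0\kappa n}$ on at least half of $\mathcal A$. On at least a quarter of $\mathcal A$ we therefore have
$$|r|\le C'\big(2e^{2C_0}/M\big)^{\kappa n}.$$
Fix $M>2e^{2C_0}$ and let $n\to\infty$. The set $\{r=0\}$ has area at least $|\mathcal A|/4$.

**Step 2: $r$ vanishes almost everywhere.** Suppose some $b_j$ is nonzero. For large $n$, the rational function $r_n=\sum_{j<n}b_j/(t-t_j)$ is not identically zero, and it has at most $2n$ zeros and poles in total.

Let $D$ be any disc containing $\mathcal A$. Then $\int_D|r-r_n|\,dA\le C_Dq^n$. By the Borel–Cantelli lemma, for almost every $t\in D$ we have $|r(t)-r_n(t)|\le q^{n/2}$ for all large $n$.

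Put $c=\tfrac12\log(1/q)$, and define
$$f_n=\min\Big\{1,\ \max\Big\{0,\ -\frac{\log|r_n|}{cn}\Big\}\Big\}.$$
Almost everywhere, $f_n\to1$ where $r=0$, and $f_n\to0$ where $r\ne0$. The functions $f_n$ are locally Lipschitz, and
$$|\nabla f_n|\le\frac1{cn}\Big|\frac{r_n'}{r_n}\Big|\le\frac1{cn}\sum_a\frac1{|t-a|},$$
where $a$ runs over the zeros and poles of $r_n$, with multiplicity. So $(f_n)$ is bounded in the Sobolev space $W^{1,3/2}(D)$.

Its limit, the indicator function of $\{r=0\}$, belongs to the same space. A Sobolev function on a disc that takes only the values $0$ and $1$ is constant. By Step 1, the constant is $1$. Since $D$ was arbitrary, $r=0$ almost everywhere. Then $\sum_jb_j\delta_{t_j}=0$, so every $b_j$ vanishes, a contradiction. ∎

## References

- M. Chamberland and D. Siegel (2001). Polynomial solutions to Dirichlet problems. *Proc. Amer. Math. Soc.* 129.
- P. Ebenfelt (1992). Singularities encountered by the analytic continuation of solutions to Dirichlet's problem. *Complex Variables* 20.
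- J. B. Garnett and D. E. Marshall (2005). *Harmonic Measure*. Cambridge University Press.
- L. J. Hansen and H. S. Shapiro (1994). Functional equations and harmonic extensions. *Complex Variables* 24.
- D. Khavinson and E. Lundberg (2018). *Linear Holomorphic Partial Differential Equations and Classical Potential Theory*. American Mathematical Society.
- D. Khavinson and H. S. Shapiro (1992). Dirichlet's problem when the data is an entire function. *Bull. London Math. Soc.* 24.
- D. Khavinson and N. Stylianopoulos (2010). Recurrence relations for orthogonal polynomials and algebraicity of solutions of the Dirichlet problem. In *Around the Research of Vladimir Maz'ya II*. Springer.
- S.-Y. Lee, M. Lyubich, N. G. Makarov and S. Mukherjee (2023). Dynamics of Schwarz reflections: the mating phenomena. *Ann. Sci. Éc. Norm. Supér.* 56.
- E. Lundberg (2009). Dirichlet's problem and complex lightning bolts. *Comput. Methods Funct. Theory* 9.
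- E. Lundberg and H. Render (2011). The Khavinson–Shapiro conjecture and polynomial decompositions. *J. Math. Anal. Appl.* 376.
- T. Ransford (1995). *Potential Theory in the Complex Plane*. Cambridge University Press.
- H. Render (2008). Real Bargmann spaces, Fischer decompositions, and sets of uniqueness for polyharmonic functions. *Duke Math. J.* 142.
- W. T. Ross and H. S. Shapiro (2002). *Generalized Analytic Continuation*. American Mathematical Society.
- M. Sakai (1981). Null quadrature domains. *J. Analyse Math.* 40.
- H. S. Shapiro (1989). An algebraic theorem of E. Fischer, and the holomorphic Goursat problem. *Bull. London Math. Soc.* 21.
- N. Tepakbong, J. Fan, X. Zhou and D.-X. Zhou (2026). $H^2(\Omega)$ a priori error bounds for boundary-adapted PINNs solving elliptic Dirichlet problems. arXiv:2607.19167.
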